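\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ac}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ent}{Ent}

\title[Exponential cut-off and stochastic wave equations]{Gaussian measures with exponential cut-off and the steady state of the stochastic cubic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
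We prove that the steady state of the damped cubic wave equation driven by the noise $\jb{\nabla}^{-s}\xi$ is equivalent to the Gaussian steady state of the linear equation, and has finite entropy relative to it. On $\T^2$ this holds for every $s>0$, that is for all the invariant measures constructed by Forlano and Tolomeo. On $\T^3$ it holds for $s>1$. As a consequence the Gaussian measure is quasi-invariant uniformly in time. The proof compares the steady state with a Gaussian measure carrying an exponential cut-off on a non-conserved Sobolev norm.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The setting}
Starting with \cite{Tz}, many Hamiltonian PDEs have been shown to transport Gaussian measures into equivalent ones, see for instance \cite{OT,GOTW,GLT,ST,TV}. These theorems concern finite times. When friction and a random force are added, the system relaxes to a steady state and the same question can be asked at $t=\infty$: does the steady state have a density with respect to the Gaussian steady state of the linear problem? Out of thermal equilibrium there is no formula from which to read the answer.

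Our purpose is to settle this question for the cubic wave equation. The main tool is the idea of Genovese, Luc\`a and Tzvetkov \cite{GLT} of weighting a Gaussian measure by $\exp(-\|u\|^{2r})$, where $r$ is large and the norm need not be conserved. It suits our problem because a random force leaves no conserved quantity on which a rigid cut-off could be placed.

We begin with the Gaussian measures. Let $d\in\{2,3\}$ and let $\T^d=(\R/2\pi\Z)^d$ carry the normalised Lebesgue measure. We set $D:=(1-\Delta)^{1/2}$ and $\HH^a:=H^a\times H^{a-1}$, all functions being real valued. Let $\{e_j\}$ be the real trigonometric orthonormal basis of $L^2$, with $De_j=\omega_je_j$. For $s>d/2-1$ we denote by $\mu$ the law on $\HH^0$ of
\begin{equation}\label{mu}
\Big(\sum_j \frac{g_j}{\omega_j^{s+1}}\,e_j,\ \sum_j\frac{g_j'}{\omega_j^{s}}\,e_j\Big),
\end{equation}
where $g_j,g_j'$ are independent standard Gaussian variables. Its Cameron--Martin space is $\HH^{s+1}$, and $\mu(\HH^a)=1$ exactly when $a<s+1-d/2$.

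\subsection{The stochastic wave equation}
We consider
\begin{equation}\label{eq}
\LL u+u^3=\sqrt2\,D^{-s}\xi,\qquad \LL:=\partial_t^2+\partial_t+1-\Delta,
\end{equation}
where $\xi=\partial_tW$ and $W$ is a cylindrical Wiener process on $L^2(\T^d)$. Without the cubic term, $\mu$ is invariant.

Let $S(t)$ be the propagator of $\LL$, which has norm $\lesssim e^{-t/2}$ on every $\HH^a$. By a \emph{solution} we mean an adapted process $X=(u,\partial_tu)$, on a filtered probability space carrying $W$, such that almost surely $X\in C([0,\infty);\HH^0)$, $u\in L^3_{loc}([0,\infty);L^6)$ and
\begin{equation}\label{mild}
X(t)=S(t)X(0)+\sqrt2\int_0^tS(t-\tau)\big(0,D^{-s}dW(\tau)\big)-\int_0^tS(t-\tau)\big(0,u^3(\tau)\big)\,d\tau .
\end{equation}
Solutions are pathwise unique. Indeed the difference of two solutions with the same datum and noise lies in $C([0,\infty);\HH^1)$, and it vanishes by Gronwall's lemma since $\|u^3-\tilde u^3\|_{L^2}\lesssim(\|u\|_{L^6}^2+\|\tilde u\|_{L^6}^2)\|u-\tilde u\|_{H^1}$. A probability measure $\nu$ on $\HH^0$ is \emph{invariant} if there is a solution whose law at every time is $\nu$.

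For $s=0$ and $d=2$ the equation has to be renormalised and it preserves a Gibbs measure \cite{GKOT}. For $s>0$ no invariant measure is explicit. Forlano and Tolomeo \cite{FT1} proved that for $d=2$ and every $s>0$ equation \eqref{eq} defines a Markov process on a Banach space of full $\mu$-measure, and that this process has exactly one invariant measure. They later showed \cite{FT2} that the solution with initial law $\mu$ has, at each finite time, a law absolutely continuous with respect to $\mu$. This property need not survive the limit $t\to\infty$. To our knowledge it has remained open, for every $s>0$, whether the invariant measure has a density.

For parabolic equations the corresponding problem was solved by Mattingly and Suidan \cite{MS} for hyperviscous fluids (see also \cite{MRS}), and by Coe, Hairer and Tolomeo \cite{CHT} for the two-dimensional Navier--Stokes equation. There the transition probabilities from a single point are already equivalent to the Gaussian measure. This mechanism is absent for wave equations, which keep the singularities of the datum forever and fail to be strong Feller, see the discussion in \cite{To}.

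\subsection{Equivalence of the steady state and $\mu$}
We write $\Ent(\nu|\mu):=\int\log\frac{d\nu}{d\mu}\,d\nu$ if $\nu\ll\mu$, and $\Ent(\nu|\mu):=\infty$ otherwise.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$ and $s>d-2$. Equation \eqref{eq} has an invariant measure $\nu$ such that
\[
\Ent(\nu|\mu)<\infty\qquad\text{and}\qquad \frac{d\nu}{d\mu}>0\quad\mu\text{-almost everywhere.}
\]
No other invariant measure is absolutely continuous with respect to $\mu$. If $d=2$, then $\nu$ is the unique invariant measure of \cite{FT1}.
\end{theorem}

In dimension two the theorem covers the whole range of \cite{FT1}. In dimension three the equation needs no renormalisation for $s>1/2$, but we do not treat $1/2<s\le1$, where the series of Lemma \ref{sum} diverges. The restriction $d\leq3$ enters through the same series. A dimensional obstruction to quasi-invariance was found for Schr\"odinger flows in \cite{Coe}.

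The first consequence makes the quasi-invariance theorem of \cite{FT2} uniform in time and extends it to three dimensions.

\begin{corollary}\label{cor1}
Under the assumptions of Theorem \ref{main}, there is a solution with initial law $\mu$. Its law $\mu_t$ at time $t$ is equivalent to $\mu$, and the densities $\{d\mu_t/d\mu\}_{t\geq0}$ are uniformly integrable in $L^1(\mu)$.
\end{corollary}

The entropy bound also determines the spectrum of the steady state at high frequencies.

\begin{corollary}\label{cor2}
Under the assumptions of Theorem \ref{main},
\[
\sum_j\Big(\omega_j^{2s+2}\int\jb{u,e_j}^2\,d\nu-1\Big)^2<\infty .
\]
\end{corollary}

\subsection{Comments on the method}
We bound the entropy of the invariant measures $\nu_N$ of the Galerkin truncations uniformly in $N$. Girsanov's theorem does not apply directly, because $u^3$ is not in $H^s$. We use instead a variant of the renormalised energy of Oh and Tzvetkov \cite{OT}, which is also behind \cite{GOTW,FT2}. It writes the nonlinearity as a gradient plus a cubic defect $Z_N$. The argument then rests on two inequalities going in opposite directions:
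\begin{align}
\Ent(\nu_N|\mu_N)&\leq C_0\int\big(\|Z_N(u)\|_{H^{-s}}^2+\|u\|_{W^{\sigma,6}}^6\big)\,d\nu_N,\label{up}\\
\lambda\int\|Z_N(u)\|^2_{H^{-s}}\,d\nu_N&\leq\Ent(\nu_N|\mu_N)+\int\|u\|_{W^{\sigma,6}}^{2r}\,d\nu_N+C_\lambda\qquad\text{for every }\lambda>0.\label{down}
\end{align}

Inequality \eqref{down} is the contribution of the exponential cut-off. The polynomial $\|Z_N\|^2_{H^{-s}}$ has degree six, so it has no exponential moment under $\mu$. After inserting the weight $\exp(-\|u\|_{W^{\sigma,6}}^{2r})$ it has all of them. In \cite{GLT} the price of the weight is its derivative along the flow. Here the price is its average in the steady state, a polynomial moment which the friction controls. We estimate the exponential moments variationally, in the spirit of \cite{BG}.

The first step towards \eqref{up} is a bound on the Fisher information in the style of Bogachev and R\"ockner \cite{BR}. Since the noise acts only on $\partial_tu$, this bound sees only half of the variables. To recover the other half we observe that $\nu_N$ is also stationary for an auxiliary equation in which every mode is critically damped. To that equation we apply a version of the time shift of \cite{MS}.

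The positivity of the density uses a second exponential cut-off, placed on the dyadic increments of the renormalised energy.

\subsection{Organisation of the paper}
Section \ref{s:det} contains the deterministic estimates on the modified energy, and Section \ref{s:mom} the moment bounds for the truncated equation. In Section \ref{s:cut} we study the measures with exponential cut-off and obtain \eqref{down}. In Section \ref{s:ent} we prove \eqref{up} and construct $\nu$. Section \ref{s:pos} shows that the density is positive. In Section \ref{s:end} we prove uniqueness and the corollaries.

\subsection{Notations}
From now on $s>d-2$, and
\[
\sigma:=s+1-\tfrac d2-\e,\qquad\gamma:=\min(1,2s),
\]
where $\e>0$ is fixed and small in terms of $d$ and $s$. In particular $\sigma>\max(0,s-1)$, and $\sigma>1/2$ if $d=3$. Constants may depend on $d,s,\e$ and on the order of the moments considered, but never on $N$. The letters $N,K$ denote dyadic integers. The projection on the frequencies $|n|\leq N$ is $\Pi_N$, its range is $E_N$, and $\mu_N$ is the marginal of $\mu$ on $E_N\times E_N$. We write $\|u\|_{W^{a,q}}:=\|D^au\|_{L^q}$ and $\jb{n}:=(1+|n|^2)^{1/2}$. The Leibniz rule gives, for $a\geq0$,
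\begin{equation}\label{leib}
\|f_1f_2f_3\|_{H^a}\lesssim\prod_{i=1}^3\|f_i\|_{W^{a,6}},\qquad\|u^3\|_{H^a}\lesssim\|u\|_{L^{12}}^2\|u\|_{W^{a,3}} .
\end{equation}
We use freely the Gaussian Poincar\'e and concentration inequalities, and the equivalence of all moments of a Hilbert-valued Gaussian polynomial of given degree.

\section{Modified energy estimates}\label{s:det}

Consider the symmetric trilinear operator
\[
T(f_1,f_2,f_3):=\tfrac12\big(f_2f_3D^{2s}f_1+f_1f_3D^{2s}f_2+f_1f_2D^{2s}f_3-D^{2s}(f_1f_2f_3)\big),
\]
whose symbol is
\[
M(n_1,n_2,n_3):=\tfrac12\big(\jb{n_1}^{2s}+\jb{n_2}^{2s}+\jb{n_3}^{2s}-\jb{n}^{2s}\big),\qquad n:=n_1+n_2+n_3 .
\]
For $u\in E_N$, and with $c_N:=\sum_{|n|\leq N}\jb{n}^{-2}$, we set
\[
R_N(u):=\tfrac12\jb{D^{2s}u,u^3}-\tfrac32c_N\|u\|_{L^2}^2,\qquad Z_N(u):=\Pi_NT(u,u,u)-3c_Nu .
\]
Differentiating, we find that the gradient of $R_N$ for the $L^2$ product on $E_N$ is
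\begin{equation}\label{grad}
\nabla_uR_N=D^{2s}\Pi_N(u^3)+Z_N(u).
\end{equation}
Thus the derivative of $\frac12\|X\|^2_{\HH^{s+1}}+R_N(u)$ along the truncated Hamiltonian flow is $\jb{\partial_tu,Z_N(u)}$. We need two estimates on $T$.

\begin{lemma}\label{sum}
If $\e$ is small enough, then
\[
\sum_{n_1,n_2,n_3\in\Z^d}\frac{\max_i\jb{n_i}^{2\e}\,|M(n_1,n_2,n_3)|^2}{\jb{n_1}^{2s+2}\jb{n_2}^{2s+2}\jb{n_3}^{2s+2}\jb{n}^{2s}}<\infty .
\]
\end{lemma}

\begin{proof}
By symmetry we may assume $\jb{n_i}\simeq N_i$ with $N_1\geq N_2\geq N_3$. The sum of $\jb{n_3}^{-2s-2}$ over $n_3$ is finite, because $2s+2>d$.

If $N_1\gg N_2$, then $\jb n\simeq N_1$, and the mean value theorem gives
\[
|M|\lesssim N_1^{2s-1}N_2+N_2^{2s}\lesssim N_1^{2s}(N_2/N_1)^\gamma .
\]
The contribution of $N_1,N_2$ is then $\lesssim N_1^{d-2-2\gamma+2\e}N_2^{2\gamma+d-2-2s}$. Summing over $N_2\le N_1$ we get at most $CN_1^{3\e}\big(N_1^{d-2-2\gamma}+N_1^{2(d-2-s)}\big)$.

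If $N_1\simeq N_2$, we use $|M|\lesssim N_1^{2s}$ and sum over $n_1$, $n_3$ and $|n|\lesssim N_1$. This gives at most $CN_1^{3\e}\big(N_1^{d-4}+N_1^{2(d-2-s)}\big)$.

The exponents $d-2-2\gamma$, $d-4$ and $d-2-s$ are negative, so we can sum over $N_1$.
\end{proof}

\begin{lemma}\label{tri}
If $\e$ is small enough, then
\[
\|T(f,h,h)\|_{H^{-s}}\lesssim\|f\|_{W^{\sigma,6}}\|h\|_{W^{\sigma,6}}\|h\|_{H^{s+1-\e}} .
\]
\end{lemma}

\begin{proof}
We split each argument into smooth Littlewood--Paley blocks and consider $T(f_{K_0},h_{K_1},h_{K_2})$, where by symmetry $K_1\geq K_2$. We measure $h_{K_1}$ in $H^{s+1-\e}$ and the other two blocks in $W^{\sigma,6}$. Dividing by the three norms, and using Bernstein's inequality with $d\le3$, we may assume
\[
\|f_{K_0}\|_{L^6}\leq K_0^{-\sigma},\quad\|h_{K_2}\|_{L^6}\leq K_2^{-\sigma},\quad\|h_{K_1}\|_{L^2}\leq K_1^{-s-1+\e},\quad\|h_{K_1}\|_{L^6}\lesssim K_1^{-s+\e}.
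\]
Call $\phi_1,\phi_2,\phi_3$ the three blocks, ordered so that their frequencies satisfy $L_1\geq L_2\geq L_3$. The block $h_{K_1}$ is $\phi_1$ or $\phi_2$. It suffices to prove $\|T(\phi_1,\phi_2,\phi_3)\|_{H^{-s}}\lesssim L_1^{-c}$ for some $c>0$.

Suppose first that $L_1\gg L_2$. The output has frequency $\simeq L_1$, and
\[
2T(\phi_1,\phi_2,\phi_3)=-[D^{2s},\phi_2\phi_3]\phi_1+\phi_1\phi_3D^{2s}\phi_2+\phi_1\phi_2D^{2s}\phi_3 .
\]
In the commutator we can localise $D^{2s}$ smoothly to frequencies $\simeq L_1$. Its kernel $k$ then satisfies $\int|x||k(x)|\,dx\lesssim L_1^{2s-1}$, so the commutator is $\lesssim L_1^{2s-1}\|\nabla(\phi_2\phi_3)\|_{L^3}\|\phi_1\|_{L^6}$ in $L^2$. Hence
\[
\|T(\phi_1,\phi_2,\phi_3)\|_{H^{-s}}\lesssim L_1^s(L_2/L_1)^\gamma\prod_{i=1}^3\|\phi_i\|_{L^6}.
\]
If $\phi_1=h_{K_1}$, this is at most
\[
CL_1^{\e}(L_2/L_1)^\gamma L_2^{-\sigma}\lesssim L_1^{\e-\min(\gamma,\sigma)}.
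\]
If $\phi_2=h_{K_1}$, it is at most
\[
CL_1^{s-\sigma}(L_2/L_1)^\gamma L_2^{-s+\e}\lesssim L_1^{\frac d2-1+2\e-\min(\gamma,s)}.
\]
Both exponents are negative for small $\e$.

Suppose now that $L_1\simeq L_2$. We put $h_{K_1}$ in $L^2$ and the other blocks in $L^6$, and we obtain
\[
\|T(\phi_1,\phi_2,\phi_3)\|_{L^{6/5}}\lesssim L_1^{2s}L_1^{-s-1+\e}L_1^{-\sigma}=L_1^{\frac d2-2+2\e}.
\]
Since $L^{6/5}\subset H^{-d/3}$ and the output has frequency $\lesssim L_1$, passing to $H^{-s}$ costs a factor $\max(1,L_1^{d/3-s})$. The result is $\lesssim L_1^{-1/3+2\e}$ in both dimensions.
\end{proof}

\section{Control of Sobolev norms for the truncated equation}\label{s:mom}

We study the stochastic differential equation on $E_N\times E_N$
\begin{equation}\label{eqN}
\LL u+\Pi_N(u^3)=\sqrt2\,D^{-s}\Pi_N\xi .
\end{equation}
The energy estimate below adapts the one of Burq and Tzvetkov \cite{BT}. For $d=2$ see also \cite{FT1}.

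\begin{proposition}\label{mom}
Equation \eqref{eqN} has an invariant probability measure $\nu_N$ such that, for all $q<\infty$,
\[
\sup_N\int\big(\|u\|_{W^{\sigma,6}}+\|\partial_tu\|_{H^{\sigma-1}}\big)^q\,d\nu_N<\infty .
\]
\end{proposition}

\begin{proof}
Let $u$ solve \eqref{eqN} with zero data. Write $u=\Psi+v$, where $\Psi$ solves the linear equation with the same force and zero data. Thus $\LL v+\Pi_N(u^3)=0$. We call a random quantity \emph{controlled} if each of its moments is bounded uniformly in $t\ge0$ and $N$. By the Krylov--Bogoliubov argument it is enough to show that $\|u(t)\|_{W^{\sigma,6}}+\|\partial_tu(t)\|_{H^{\sigma-1}}$ is controlled.

\emph{The linear part.} The variable $D^a\Psi(t,x)$ is Gaussian, with variance $\lesssim\sum_n\jb n^{2a-2s-2}$. Hence $\|\Psi(t)\|_{W^{\sigma,p}}$ is controlled for all $p<\infty$, and so is $\|\partial_t\Psi(t)\|_{H^{\sigma-1}}$. Let $z:=(1-\Pi_K)\Psi$. In the same way, by the Sobolev embedding, $\|z(t)\|_{L^\infty}$ is controlled and has mean $\lesssim K^{-c}$ for some $c>0$.

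Since $s+1>d/2$, a shift of $\xi$ by $h\in L^2_{t,x}$ changes $z$ by at most $CK^{-c}\|h\|_{L^2_{t,x}}$ in $L^2_tL^\infty_x$. Therefore $\int_\tau^t\|z\|_{L^\infty}$ is Lipschitz in the Cameron--Martin directions, with constant $CK^{-c}(t-\tau)^{1/2}$. Gaussian concentration yields
\begin{equation}\label{conc}
\E\exp\Big(\lambda\int_\tau^t\|z\|_{L^\infty}\Big)\leq\exp\big(C(\lambda+\lambda^2)K^{-c}(t-\tau)\big),\qquad\lambda>0 .
\end{equation}

\emph{The energy.} The functions $w:=v+\Pi_K\Psi$ and $p:=\partial_tv$ solve
\[
\partial_tw=p+\Pi_K\partial_t\Psi,\qquad\partial_tp=-p-D^2w-\Pi_N(w^3)+D^2\Pi_K\Psi-\Pi_N\big((w+z)^3-w^3\big).
\]
Set
\[
\mathcal E:=\tfrac14\|p\|_{L^2}^2+\tfrac14\|w+p\|_{L^2}^2+\tfrac12\|w\|_{H^1}^2+\tfrac14\|w\|_{L^4}^4 .
\]
If $\Psi=0$, then $\mathcal E'=-\frac12(\|p\|_{L^2}^2+\|w\|_{H^1}^2+\|w\|_{L^4}^4)$. The terms containing $\Pi_K\Psi$ add at most
\[
C(1+\mathcal E)^{3/4}\big(\|\Pi_K\Psi\|_{H^2}+\|\Pi_K\partial_t\Psi\|_{H^2}\big).
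\]
Moreover $\|(w+z)^3-w^3\|_{L^2}\lesssim\|z\|_{L^\infty}\mathcal E^{1/2}+\|z\|_{L^\infty}^3$. By Young's inequality,
\[
\mathcal E'\leq\big(-c_0+C\|z\|_{L^\infty}\big)\mathcal E+B_K(t),
\]
where $c_0>0$ and $C$ do not depend on $K$, and $B_K(t)$ is controlled for each fixed $K$. This shows in passing that the solutions of \eqref{eqN} are global for all data. With zero data we get
\[
\|\mathcal E(t)\|_{L^q(\PP)}\leq\int_0^te^{-c_0(t-\tau)}\big\|e^{C\int_\tau^t\|z\|_{L^\infty}}\big\|_{L^{2q}(\PP)}\|B_K(\tau)\|_{L^{2q}(\PP)}\,d\tau .
\]
By \eqref{conc} this is bounded if $K$ is large in terms of $q$. So $\|(v,\partial_tv)(t)\|_{\HH^1}$ is controlled, and therefore so is $\|u(t)\|_{L^6}$.

\emph{Higher regularity.} On $I=[t,t+1]$ we have
\[
\|v\|_{L^4(I;L^{12})}\lesssim\|(v,\partial_tv)(t)\|_{\HH^1}+\|(\partial_t^2-\Delta)v\|_{L^1(I;L^2)} .
\]
For $d=2$ this follows from the Sobolev embedding. For $d=3$ it is a Strichartz estimate \cite{KT}, transferred to the torus by finite speed of propagation. The right hand side is controlled, hence so is $\|u\|_{L^4(I;L^{12})}$.

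Let $0\le a\leq\sigma$ and suppose that $\|v(t)\|_{H^{a+1/2}}$ is controlled. Since $H^{a+1/2}\subset W^{a,3}$, \eqref{leib} shows that
\[
\|u^3\|_{L^1(I;H^a)}\lesssim\|u\|^2_{L^4(I;L^{12})}\|u\|_{L^2(I;W^{a,3})}
\]
is controlled. By Duhamel's formula and the decay of $S(t)$, so is $\|(v,\partial_tv)(t)\|_{\HH^{a+1}}$. Starting from $a=\min(\frac12,\sigma)$ we reach $a=\sigma$ in finitely many steps. We conclude by the embedding $H^{\sigma+1}\subset W^{\sigma,6}$.
\end{proof}

\section{Gaussian measures with exponential cut-off}\label{s:cut}

Let $Y$ be the first series in \eqref{mu} and let $Y_N:=\Pi_NY$. Denote by $Q_N$ the random operator $h\mapsto T(Y_N,Y_N,h)-c_Nh$, and set
\[
\mathcal Y_N:=1+\|Y_N\|_{W^{\sigma,6}}+\|Z_N(Y_N)\|_{H^{-s}}+\|Q_N\|_{HS(H^{s+1-\e},H^{-s})},
\]
where $HS$ is the Hilbert--Schmidt norm.

\begin{lemma}\label{chaos}
For all $q<\infty$ we have $\sup_N\E\,\mathcal Y_N^q<\infty$. Moreover
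\[
\E\|Z_N(Y_N)-Z_{N/2}(Y_{N/2})\|^2_{H^{-s}}\lesssim N^{-2\e}.
\]
\end{lemma}

\begin{proof}
We have $\E|\widehat Y(n)|^2=\jb n^{-2s-2}$ and $M(n_1,-n_1,n_3)=\jb{n_1}^{2s}$. It follows that $\E\,T(Y_N,Y_N,h)=c_Nh$ for every deterministic $h$. Hence $Q_N$ and $Z_N(Y_N)$ are the Wick ordered forms of $T(Y_N,Y_N,\cdot)$ and $\Pi_NT(Y_N,Y_N,Y_N)$. By the orthogonality of Wick monomials, the second moments of the last two terms of $\mathcal Y_N$ are bounded by a multiple of the series of Lemma \ref{sum}. Higher moments follow from the second ones, and the bound on $\|Y_N\|_{W^{\sigma,6}}$ is standard. In the difference $Z_N(Y_N)-Z_{N/2}(Y_{N/2})$ only frequencies with $\max_i|n_i|>N/6$ appear, which gives the factor $N^{-2\e}$.
\end{proof}

For $r$ large we define the cut-off measures
\[
\rho_N:=\exp\big(-\|u\|_{W^{\sigma,6}}^{2r}\big)\,\mu_N .
\]

\begin{proposition}\label{cut}
Let $r>3(s+1)/\e$. For every $\lambda>0$,
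\[
\sup_N\int\exp\big(\lambda\|Z_N(u)\|_{H^{-s}}^2\big)\,d\rho_N<\infty .
\]
\end{proposition}

\begin{proof}
Let $u=Y_N+h$ with $h\in E_N$. Then
\[
Z_N(u)=Z_N(Y_N)+\Pi_N\big(3Q_Nh+3T(Y_N,h,h)+T(h,h,h)\big).
\]
Put $B:=\mathcal Y_N+\|u\|_{W^{\sigma,6}}$, so that $\|h\|_{L^2}\leq\|h\|_{W^{\sigma,6}}\leq B$. Let $\theta:=\e/(s+1)$. Lemma \ref{tri} and interpolation give
\[
\|Z_N(u)\|_{H^{-s}}\lesssim B^2\big(1+\|h\|_{H^{s+1-\e}}\big)\lesssim B^3\big(1+\|h\|^{1-\theta}_{H^{s+1}}\big).
\]
Since $2r>6/\theta$, two applications of Young's inequality yield
\begin{equation}\label{point}
\lambda\|Z_N(u)\|^2_{H^{-s}}-\|u\|_{W^{\sigma,6}}^{2r}\leq\tfrac12\|h\|_{H^{s+1}}^2+C_\lambda\mathcal Y_N^{2r}.
\end{equation}

Call $\mathcal F(u)$ the left hand side and let $L>0$. The Gibbs variational formula reads
\[
\log\int e^{\min(\mathcal F,L)}\,d\mu_N=\sup_m\Big(\int\min(\mathcal F,L)\,dm-\Ent(m|\mu_N)\Big),
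\]
the supremum being over the probability measures of finite entropy. By Talagrand's inequality \cite{Ta}, the $u$-marginal of any such $m$ is the law of $Y_N+h$ for some random $h\in E_N$ with $\E\|h\|_{H^{s+1}}^2\leq2\Ent(m|\mu_N)$. By \eqref{point} the supremum is at most $C_\lambda\E\,\mathcal Y_N^{2r}$. We conclude by letting $L\to\infty$ and using Lemma \ref{chaos}.
\end{proof}

The entropy inequality $\int\mathcal F\,d\nu_N\leq\Ent(\nu_N|\mu_N)+\log\int e^{\mathcal F}d\mu_N$ now gives \eqref{down}.

\section{Entropy of the finite-dimensional steady states}\label{s:ent}

In this section we prove the first part of Theorem \ref{main}. We use on $E_N\times E_N$ the coordinates $x:=D^su$ and $y:=D^s\partial_tu$. Their components in the basis $\{e_j\}$ are $x_j,y_j$, and $|\cdot|$ is the $L^2$ norm. The density of $\mu_N$ is proportional to $\exp(-\frac12|Dx|^2-\frac12|y|^2)$. The generator of \eqref{eqN} is $\OO+\Ac$, where
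\[
\OO:=\Delta_y-y\cdot\nabla_y,\qquad\Ac:=y\cdot\nabla_x-(D^2x+G(x))\cdot\nabla_y,\qquad G(x):=D^s\Pi_N(u^3).
\]
Since $[\partial_{y_j},\Ac]=\partial_{x_j}$, H\"ormander's theorem shows that $\nu_N$ has a smooth density. We define its \emph{score} by
\[
\varsigma:=\nabla_y\log\frac{d\nu_N}{d\mu_N}
\]
where the density is positive, and $\varsigma:=0$ elsewhere.

\begin{proposition}\label{ent}
We have $\sup_N\Ent(\nu_N|\mu_N)<\infty$.
\end{proposition}

\begin{proof}
By \eqref{leib} and $\sigma>s-1$ we have $|D^{-1}G|\lesssim\|u\|^3_{W^{\sigma,6}}$. So Lemmas \ref{fisher} and \ref{hypo} below give \eqref{up}. In particular $\Ent(\nu_N|\mu_N)$ is finite for each $N$, because $\nu_N$ has moments of all orders. We insert \eqref{down} with $\lambda=2C_0$ into \eqref{up} and use Proposition \ref{mom}. The result is $\Ent(\nu_N|\mu_N)\leq\frac12\Ent(\nu_N|\mu_N)+C$.
\end{proof}

We regard $g_N:=d\nu_N/d\mu_N$ as a probability density on $(\HH^0,\mu)$. By Proposition \ref{ent} the sequence $\{g_N\}$ is uniformly integrable. We pass once and for all to a subsequence which converges weakly in $L^1(\mu)$ to some $g$, and we set $\nu:=g\mu$.

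\begin{proposition}\label{inv}
The measure $\nu$ is invariant for \eqref{eq}. It satisfies $\Ent(\nu|\mu)<\infty$ and $\int\|u\|^q_{W^{\sigma,6}}d\nu<\infty$ for all $q<\infty$.
\end{proposition}

\begin{proof}
The measure $\nu_N$ is the image of $g_N\mu$ under $\Pi_N$. By uniform integrability, $\nu_N\to\nu$ weakly on $\HH^0$. The two bounds follow by lower semicontinuity.

Let $X_N=(u_N,\partial_tu_N)$ be the stationary solution of \eqref{eqN} with law $\nu_N$, and consider the three terms in its Duhamel formula on $[0,T]$. The first two are tight in $C([0,T];\HH^0)$. By Proposition \ref{mom} the third is bounded in probability in $C([0,T];\HH^1)\cap C^{1/2}([0,T];\HH^0)$, so it is tight as well.

By Skorokhod's theorem we may assume that, along a subsequence, $X_N$ and its driving noise converge almost surely, locally uniformly in time, to a pair $(X,W)$. The increments of $W$ after time $t$ are independent of $(X,W)$ up to time $t$, since this property passes to the limit. We interpolate the convergence in $C([0,T];L^2)$ with the bound in $L^3(0,T;W^{\sigma,6})$, and obtain $u_N\to u$ in $L^3(0,T;L^6)$ in probability. Hence \eqref{mild} holds, and $X(t)$ has law $\nu$ for all $t$.
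\end{proof}

It remains to prove the two lemmas behind \eqref{up}. We start from an identity which will be needed again in Section \ref{s:pos}. Given a polynomial $U(x)$, let
\begin{equation}\label{ref}
\pi:=e^{-U}\mu_N,\qquad f:=\frac{d\nu_N}{d\pi},\qquad\zeta:=\nabla_xU-G .
\end{equation}
On test functions $\OO$ is symmetric in $L^2(\pi)$, and $\int\Ac\psi\,d\pi=\int\psi\,(y\cdot\zeta)\,d\pi$. So the invariance of $\nu_N$ means that $\OO f-\Ac f+(y\cdot\zeta)f=0$. For a smooth function $\Phi$ this implies
\[
(\OO-\Ac)\Phi(f)=\Phi''(f)|\nabla_yf|^2-(y\cdot\zeta)f\Phi'(f).
\]
Therefore, for $\psi\in C_c^\infty$,
\begin{equation}\label{id}
\int\psi\,\Phi''(f)|\nabla_yf|^2d\pi=\int\Phi(f)(\OO+\Ac)\psi\,d\pi+\int\psi\,(y\cdot\zeta)\big(f\Phi'(f)-\Phi(f)\big)d\pi .
\end{equation}
To remove the condition on the support we use $\psi_L:=\psi_*((|x|^2+|y|^2)/L)$, where $\psi_*$ is smooth, non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For fixed $N$, the first and second derivatives of $\psi_L$ are bounded by $L^{-1}$ times a fixed polynomial.

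\begin{lemma}\label{fisher}
We have $\int|\varsigma|^2d\nu_N\leq\int\|Z_N(u)\|^2_{H^{-s}}d\nu_N$.
\end{lemma}

\begin{proof}
Take $U=R_N$ in \eqref{ref}. Then $\zeta=D^{-s}Z_N$ by \eqref{grad}, and $\nabla_yf=f\varsigma$. Let $\vartheta\in C_c^\infty((0,\infty);[0,1])$, and define $\Phi$ by $\Phi''(t)=\vartheta(t)/t$ and $\Phi(0)=\Phi'(0)=0$. Then $0\leq\Phi(t)\leq C_\vartheta t$. The function $\Theta(t):=t\Phi'(t)-\Phi(t)$ satisfies $\Theta'=\vartheta$ and $0\leq\Theta(t)\leq t$.

We apply \eqref{id} with $\psi=\psi_L$. The left hand side is $J_L:=\int\psi_L\vartheta(f)|\varsigma|^2d\nu_N<\infty$. The first term on the right tends to zero as $L\to\infty$, because $\nu_N$ has all moments. In the second term we integrate by parts in $y$ and get
\[
\int\zeta\cdot\nabla_y\big(\psi_L\Theta(f)\big)d\pi=\int\psi_L\vartheta(f)\,\zeta\cdot\varsigma\,d\nu_N+o(1)\leq\frac12J_L+\frac12\int|\zeta|^2d\nu_N+o(1).
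\]
We let $L\to\infty$ and then $\vartheta\uparrow1$.
\end{proof}

\begin{lemma}\label{hypo}
There is a universal constant $C$ such that
\[
\Ent(\nu_N|\mu_N)\leq C\int\big(|\varsigma|^2+|D^{-1}G|^2\big)d\nu_N .
\]
\end{lemma}

\begin{proof}
We use two known facts. The first is the superposition principle \cite{Tr}. Suppose that a diffusion operator $\mathcal G$ on $\R^n$ has Borel coefficients which are integrable for a probability measure $m$, and that $\int\mathcal G\psi\,dm=0$ for all $\psi\in C^\infty_c$. Then on any bounded time interval the martingale problem for $\mathcal G$ has a solution with all marginals equal to $m$.

The second is F\"ollmer's inequality, see \cite{Le}. If $B$ is a Brownian motion and $k$ is adapted, then the entropy of the law of $B+\int k$ relative to the Wiener measure is at most $\frac12\E\int|k|^2$.

\emph{Changing the friction.} By the definition of the score, for every $j$ and every $\psi\in C_c^\infty$,
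\[
\int\big(\partial_{y_j}^2\psi-y_j\partial_{y_j}\psi+\varsigma_j\partial_{y_j}\psi\big)d\nu_N=0 .
\]
We multiply by $2\omega_j-1$, sum over $j$ and add the result to $\int(\OO+\Ac)\psi\,d\nu_N=0$. It follows that $\nu_N$ solves the stationary Fokker--Planck equation of
\begin{equation}\label{crit}
dx_j=y_j\,dt,\qquad dy_j=\big(-\omega_j^2x_j-2\omega_jy_j+\beta_j(x,y)\big)dt+2\sqrt{\omega_j}\,dB_j,
\end{equation}
where $\beta_j:=-G_j+(2\omega_j-1)\varsigma_j$. By Lemma \ref{fisher}, $b_j:=\|\beta_j\|_{L^2(\nu_N)}$ is finite. So for $T\geq1$ there is a weak solution $\mathbf x=(x,y)$ of \eqref{crit} on $[-T,0]$ whose law at each time is $\nu_N$.

Consider the linear system obtained from \eqref{crit} by setting $\beta=0$. It leaves $\mu_N$ invariant, and its propagator $P(t)$ tends to zero as $t\to\infty$. Let $\Gamma_T(B)$ be the value at time $0$ of its solution with zero data at time $-T$. The law $m_T$ of $\Gamma_T(B)$ tends to $\mu_N$ as $T\to\infty$.

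\emph{Shifting the drift in time.} The contribution of $\beta_j$ to $x_j$ is
\[
w_j(t):=\int_0^{t+T}\tau e^{-\omega_j\tau}\beta_j(\mathbf x(t-\tau))\,d\tau .
\]
By Minkowski's inequality, $\|w_j(t)\|_{L^2(\PP)}\leq b_j\omega_j^{-2}$ and $\|w_j'(t)\|_{L^2(\PP)}\lesssim b_j\omega_j^{-1}$. Fix a smooth function $\alpha$ which vanishes on $(-\infty,-1]$ and equals $1$ near $0$, and put $\alpha_j(t):=\alpha(\omega_jt)$. Then $\alpha_jw_j$ has the same Cauchy data as $w_j$ at the times $-T$ and $0$, and
\[
(\partial_t+\omega_j)^2(\alpha_jw_j)=\alpha_j\beta_j+2\alpha_j'w_j'+(\alpha_j''+2\omega_j\alpha_j')w_j=:2\sqrt{\omega_j}\,k_j .
\]
Consequently
\[
\mathbf x(0)-P(T)\mathbf x(-T)=\Gamma_T\Big(B+\int_{-T}^{\,\cdot}k\Big).
\]
The process $k_j$ is adapted and supported in $[-1/\omega_j,0]$, and $\|k_j(t)\|_{L^2(\PP)}\lesssim b_j\omega_j^{-1/2}$. Relative entropy does not increase under the map $\Gamma_T$. Hence the entropy of the law of $\mathbf x(0)-P(T)\mathbf x(-T)$ relative to $m_T$ is at most
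\[
\frac12\sum_j\E\int_{-T}^0k_j^2\,dt\lesssim\sum_j\frac{b_j^2}{\omega_j^2}\lesssim\int\big(|D^{-1}G|^2+|\varsigma|^2\big)d\nu_N .
\]
As $T\to\infty$ the two laws converge weakly to $\nu_N$ and $\mu_N$. We conclude by the joint lower semicontinuity of relative entropy.
\end{proof}

\section{Positivity of the density}\label{s:pos}

We now prove that $\mu\ll\nu$. The reference measure $e^{-R_N}\mu_N$ of Lemma \ref{fisher} is no longer sufficient, since we need weights which are bounded uniformly in $N$. They are provided by the next lemma, which is proved at the end of the section. Functions on $E_N\times E_N$ are seen as functions on $(\HH^0,\mu)$.

\begin{lemma}\label{weight}
There are polynomials $U_N(x)$ on $E_N$ with the following properties.
\begin{enumerate}
\item $U_N\geq-C$, and $U_N$ converges in $L^2(\mu)$ to a limit $U$.
\item For each $j$, $\partial_{x_j}U_N$ converges in $L^2(\mu)$ to a limit $V_j$.
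\item $\zeta_N:=\nabla_xU_N-G$ satisfies $\sup_N\int|\zeta_N|^2d\mu<\infty$.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{pos}
We have $g>0$ $\mu$-almost everywhere.
\end{proposition}

\begin{proof}
We use \eqref{ref} with $U=U_N$, so that $\pi_N=e^{-U_N}\mu_N$ and $f_N=g_Ne^{U_N}$. For $\eta\in(0,1)$ set
\[
\delta_\eta:=e^{-1/\eta^2},\qquad\Phi(t):=(1+t/\delta_\eta)^{-\eta},\qquad\chi:=\Phi(f_N)\in(0,1].
\]
The function $\chi$ will approximate the indicator of $\{g=0\}$. We shall show that it is almost constant, first in $y$ and then in $x$. Note that $|t\Phi'|\leq\eta$ and $(\Phi')^2\leq\eta\Phi''$.

\emph{The $y$ variables.} Let $\psi\geq0$ be smooth and bounded together with its derivatives. We apply \eqref{id} to $\psi\psi_L$ and let $L\to\infty$, using monotone convergence on the left and dominated convergence on the right. This gives
\begin{equation}\label{id2}
\int\psi\,\Phi''(f_N)|\nabla_yf_N|^2d\pi_N\leq\int\chi\,\big(\OO+\Ac-y\cdot\zeta_N\big)\psi\,d\pi_N+\eta\int\psi\,|y\cdot\zeta_N|\,d\pi_N .
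\end{equation}
By Lemma \ref{weight}, $y\cdot\zeta_N$ is bounded in $L^2(\pi_N)$. So the choice $\psi=1$ yields $\int|\nabla_y\chi|^2d\pi_N\leq C\eta$. Let $\chi^0(x)$ be the Gaussian average of $\chi$ in $y$. By the Poincar\'e inequality,
\begin{equation}\label{py}
\|\chi-\chi^0\|_{L^2(\pi_N)}\leq C\sqrt\eta .
\end{equation}

\emph{The $x$ variables.} Fix $j$ and a smooth function $\varphi\geq0$ of finitely many coordinates of $x$, bounded together with its derivatives. For $N$ large we take $\psi=(1\pm\sin y_j)\varphi(x)$ in \eqref{id2}, whose left hand side is non-negative.

The function $(\OO+\Ac-y\cdot\zeta_N)\psi$ involves only the component $G_j$ of $G$, so it is bounded in $L^2(\pi_N)$ uniformly in $N$. By \eqref{py} we can replace $\chi$ with $\chi^0$, at the cost of $C_{j,\varphi}\sqrt\eta$. Next we average in $y$, using $\E[y_j\sin y_j]=\E[\cos y_j]=e^{-1/2}$. The average of $(\OO+\Ac-y\cdot\zeta_N)\psi$ is
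\[
\pm e^{-1/2}\big(\partial_{x_j}\varphi-(\omega_j^2x_j+\partial_{x_j}U_N)\varphi\big).
\]
This function has zero integral with respect to $\pi_N$. Using both signs we arrive at
\begin{equation}\label{px}
\Big|\int(1-\chi^0)\,e^{-U_N}\big(\partial_{x_j}\varphi-(\omega_j^2x_j+\partial_{x_j}U_N)\varphi\big)d\mu\Big|\leq C_{j,\varphi}\sqrt\eta .
\end{equation}
Adding a constant to $\varphi$ removes the assumption $\varphi\geq0$.

\emph{Conclusion.} Suppose that $A:=\{g=0\}$ has positive $\mu$-measure. We have $\int_Ag_N\,d\mu\to0$, so $f_N\to0$ in measure on $A$. Choose $N=N(\eta)\geq1/\eta$ such that $\mu(A\cap\{f_N>\delta_\eta\})\leq\eta$, and let $\eta\to0$. Then $\chi\to1$ in measure on $A$. By \eqref{py} and the convergence of $U_N$, the same holds for $\chi^0$.

Along a subsequence, $\chi^0$ converges weakly-$*$ in $L^\infty(\mu)$ to a function $\bar\chi(x)$, and $\bar\chi=1$ on $A$. Set $\bar g:=(1-\bar\chi)e^{-U}$. By \eqref{px} and Lemma \ref{weight},
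\[
\int\bar g\,\big(\partial_{x_j}\varphi-\omega_j^2x_j\varphi\big)d\mu=\int\bar g\,V_j\,\varphi\,d\mu
\]
for all $j$ and $\varphi$. Take for $\varphi$ the product of a function of $x_j$ and a function of the other coordinates, and apply Fubini's theorem. We find that on almost every line in the direction $x_j$ the function $V_j$ is locally integrable and $\partial_{x_j}\bar g=-V_j\bar g$ in the sense of distributions. On such a line $\bar g$ is either almost everywhere zero or almost everywhere positive.

Thus, up to null sets, the event $\{\bar g=0\}$ depends on none of the coordinates $x_j$. It contains $A$, so it has full measure by Kolmogorov's zero-one law. Hence $\bar\chi=1$, which forces $\chi\to1$ in $L^1(\mu)$.

On the other hand, for fixed $t>0$ we have $\chi\leq e^{-1/\eta}t^{-\eta}\to0$ on $\{f_N\geq t\}$. So $f_N\to0$ in measure on the whole space, and the same is true of $g_N\leq Cf_N$. This is impossible for uniformly integrable probability densities.
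\end{proof}

\begin{proof}[Proof of Lemma \ref{weight}]
Set $r_K:=R_K(Y_K)-\E R_K(Y_K)$ and $r_{1/2}:=0$. The increment $d_K:=r_K-r_{K/2}$ is a centred polynomial of degree at most four in the modes $|n|\leq K$. By \eqref{grad}, for $K\geq2$,
\[
\|\nabla_ud_K\|_{H^{-s-1}}\leq\|Z_K(Y_K)-Z_{K/2}(Y_{K/2})\|_{H^{-s}}+\|\Pi_K(Y_K^3)-\Pi_{K/2}(Y_{K/2}^3)\|_{H^{s-1}} .
\]
The first term is estimated in Lemma \ref{chaos}. With $a:=\max(s-1,0)<\sigma$, the second is at most
\[
\|Y_K^3-Y_{K/2}^3\|_{H^a}+CK^{a-\sigma}\|Y_{K/2}^3\|_{H^\sigma}.
\]
By \eqref{leib} this is $O(K^{a-\sigma})$ in $L^2(\mu)$. The Gaussian Poincar\'e inequality and the equivalence of moments then give $\kappa>0$ such that, for all $q<\infty$,
\begin{equation}\label{dK}
\|d_K\|_{L^q(\mu)}+\big\||D^{-1}\nabla_xd_K|\big\|_{L^q(\mu)}\lesssim K^{-2\kappa}.
\end{equation}

Choose an integer $\ell$ with $2\kappa\ell>1$, and define
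\[
F_N:=\sum_{K\leq N}(K^\kappa d_K)^{2\ell},\qquad U_N:=r_N+F_N .
\]
We have $|r_N|\leq\sum_{K\le N}|d_K|\lesssim F_N^{1/(2\ell)}$, so $U_N$ is bounded below uniformly in $N$. By \eqref{dK}, $r_N$, $\partial_{x_j}r_N$ and $F_N$ converge in $L^2(\mu)$. Since $|\nabla_xd_K|\lesssim K|D^{-1}\nabla_xd_K|$, H\"older's inequality gives
\[
\big\||\nabla_x(K^\kappa d_K)^{2\ell}|\big\|_{L^2(\mu)}\lesssim K^{1-2\kappa\ell}.
\]
Hence $\nabla_xF_N$ converges in $L^2(\mu;L^2(\T^d))$. This proves (1) and (2). Finally $\zeta_N=D^{-s}Z_N+\nabla_xF_N$, so (3) follows from Lemma \ref{chaos}.
\end{proof}

\section{Uniqueness and proof of the corollaries}\label{s:end}

Let $d=2$. By pathwise uniqueness, every invariant measure $\nu'\ll\mu$ is invariant for the Markov process of \cite{FT1}. It therefore equals the unique invariant measure of that process, and this applies in particular to $\nu$.

In view of Propositions \ref{inv} and \ref{pos}, the next statement completes the proof of Theorem \ref{main}. We use asymptotic coupling \cite{HMS} together with a zero-one law, as in \cite{To}.

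\begin{proposition}
Let $d=3$. Then $\nu$ is the only invariant measure which is absolutely continuous with respect to $\mu$.
\end{proposition}

\begin{proof}
By the Yamada--Watanabe theorem there is a measurable map $\mathcal U$ such that every solution whose initial law is absolutely continuous with respect to $\nu$ equals $\mathcal U(X(0),W)$. In particular the solution $X$ with initial law $\nu$ is a stationary Markov process.

Let $\varphi$ be a bounded Lipschitz function on $\HH^0$. By Birkhoff's theorem, $\frac1t\int_0^t\varphi(X(\tau))\,d\tau$ converges almost surely. For a stationary Markov process the limit is almost surely a function $\varphi^*(X(0))$ of the datum. It suffices to show that $\varphi^*$ is constant. Indeed, the same limit is then attained from any initial law $\nu'\ll\mu$, since $\mu\ll\nu$. If $\nu'$ is invariant, this gives $\int\varphi\,d\nu'=\int\varphi\,d\nu$.

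Let $h$ be a pair of trigonometric polynomials, and fix $a$ with $\max(\frac12,\sigma-1)<a<\sigma$. Let $w$ be the local solution in $\HH^{1+a}$ of
\[
\LL w+(1-\Pi_K)\big((u+w)^3-u^3\big)=0,\qquad(w,\partial_tw)(0)=h .
\]
Then $u+w$ solves \eqref{eq} with $W$ replaced by $W+\int k$, where
\[
k:=2^{-1/2}D^s\Pi_K\big((u+w)^3-u^3\big).
\]
Put $n(t):=\|(w,\partial_tw)(t)\|_{\HH^{1+a}}$ and $b(t):=\|u(t)\|_{W^{\sigma,6}}$. Both $W^{\sigma,6}$ and $H^{1+a}$ embed in the algebra $H^\sigma\cap L^\infty$. Hence
\[
n(t)\leq Ce^{-t/2}n(0)+CK^{a-\sigma}\int_0^te^{-(t-\tau)/2}(b^2+n^2)\,n\,d\tau .
\]
By the ergodic theorem $\int_0^tb^2\leq B(1+t)$ for an almost surely finite $B$. If $K$ is large in terms of $B$ and $h$, Gronwall's lemma and a continuity argument show that $w$ is global and $n(t)\lesssim e^{-t/4}n(0)$. In that case $\int_0^\infty\|k\|_{L^2}^2\,dt<\infty$, because $\int_0^\infty e^{-t/2}b^4\,dt$ is almost surely finite.

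Fix $K$ and an integer $L$, and switch $k$ off at the first time $\tau_L$ at which $n(t)$ or $\int_0^t\|k\|^2_{L^2}$ reaches $L$. By Girsanov's theorem, $W':=W+\int k$ is a Wiener process under an equivalent probability. The law of $X(0)+h$ is equivalent to $\nu$, by the Cameron--Martin theorem and the equivalence of $\nu$ and $\mu$. So $X':=\mathcal U(X(0)+h,W')$ is well defined, and its time averages of $\varphi$ converge almost surely to $\varphi^*(X(0)+h)$.

By pathwise uniqueness, $X'=X+(w,\partial_tw)$ up to time $\tau_L$. Hence $\varphi^*(X(0)+h)=\varphi^*(X(0))$ on the event that $\tau_L=\infty$ and $n(t)\to0$. The union of these events over $K$ and $L$ has probability one. Thus $\varphi^*(\cdot+h)=\varphi^*$ $\mu$-almost everywhere, for every $h$. By Kolmogorov's zero-one law, $\varphi^*$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Take the solution $X$ with law $\nu$, and multiply the underlying probability by $g(X(0))^{-1}$. This weight is positive, has mean one and depends only on the datum. So $X$ becomes a solution with initial law $\mu$, and $\mu_t$ is equivalent to $\nu$, hence to $\mu$. For every Borel set $A$ and every $L>0$,
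\[
\sup_{t\geq0}\mu_t(A)\leq L\,\nu(A)+\mu(g<1/L).
\]
Choosing first $L$ large and then $\mu(A)$ small makes the right hand side arbitrarily small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $a_j:=\omega_j^{2s+2}\int\jb{u,e_j}^2d\nu$. Since $\mu$ is a product measure, $\Ent(\nu|\mu)$ is at least the sum of the relative entropies of the one-dimensional marginals. A law with second moment $a_j$ has entropy at least $\frac12(a_j-1-\log a_j)$ relative to the standard Gaussian. So $\sum_j(a_j-1-\log a_j)<\infty$. This implies $a_j\to1$, and then $\sum_j(a_j-1)^2<\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} N.~Barashkov, M.~Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. 169 (2020).

\bibitem{BR} V.~I.~Bogachev, M.~R\"ockner, \emph{Regularity of invariant measures on finite and infinite dimensional spaces and applications}, J. Funct. Anal. 133 (1995).

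\bibitem{BT} N.~Burq, N.~Tzvetkov, \emph{Probabilistic well-posedness for the cubic wave equation}, J. Eur. Math. Soc. 16 (2014).

\bibitem{Coe} J.~Coe, \emph{Singular evolution of Gaussian measures under energy-critical and supercritical nonlinear Schr\"odinger equations}, arXiv:2611.03065.

\bibitem{CHT} J.~Coe, M.~Hairer, L.~Tolomeo, \emph{Quasi-Gaussianity of the 2D stochastic Navier--Stokes equations}, preprint (2025).

\bibitem{FT1} J.~Forlano, L.~Tolomeo, \emph{On the unique ergodicity for a class of 2 dimensional stochastic wave equations}, Trans. Amer. Math. Soc. 377 (2024), arXiv:2102.09075.

\bibitem{FT2} J.~Forlano, L.~Tolomeo, \emph{Quasi-invariance of the Gaussian measure for the two-dimensional stochastic cubic nonlinear wave equation}, preprint (2024).

\bibitem{GLT} G.~Genovese, R.~Luc\`a, N.~Tzvetkov, \emph{Transport of Gaussian measures with exponential cut-off for Hamiltonian PDEs}, arXiv:2103.04408.

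\bibitem{GKOT} M.~Gubinelli, H.~Koch, T.~Oh, L.~Tolomeo, \emph{Global dynamics for the two-dimensional stochastic nonlinear wave equations}, arXiv:2005.10570.

\bibitem{GOTW} T.~S.~Gunaratnam, T.~Oh, N.~Tzvetkov, H.~Weber, \emph{Quasi-invariant Gaussian measures for the nonlinear wave equation in three dimensions}, arXiv:1808.03158.

\bibitem{HMS} M.~Hairer, J.~C.~Mattingly, M.~Scheutzow, \emph{Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations}, Probab. Theory Relat.\ Fields 149 (2011).

\bibitem{KT} M.~Keel, T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{Le} J.~Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. H. Poincar\'e Probab. Statist. 49 (2013).

\bibitem{MRS} J.~C.~Mattingly, M.~Romito, L.~Su, \emph{The Gaussian structure of the singular stochastic Burgers equation}, Forum Math. Sigma 10 (2022).

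\bibitem{MS} J.~C.~Mattingly, T.~M.~Suidan, \emph{The small scales of the stochastic Navier--Stokes equations under rough forcing}, J. Stat. Phys. 118 (2005).

\bibitem{OT} T.~Oh, N.~Tzvetkov, \emph{Quasi-invariant Gaussian measures for the two-dimensional defocusing cubic nonlinear wave equation}, J. Eur. Math. Soc. 22 (2020).

\bibitem{ST} C.~Sun, N.~Tzvetkov, \emph{Quasi-invariance of Gaussian measures for the 3d energy critical nonlinear Schr\"odinger equation}, arXiv:2308.12758.

\bibitem{Ta} M.~Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. 6 (1996).

\bibitem{To} L.~Tolomeo, \emph{Ergodicity for the hyperbolic $P(\Phi)_2$-model}, arXiv:2310.02190.

\bibitem{TV} L.~Tolomeo, N.~Visciglia, \emph{Quasi invariant Gaussian measures for the nonlinear Schr\"odinger equation on $\T^2$}, arXiv:2512.13113.

\bibitem{Tr} D.~Trevisan, \emph{Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients}, Electron. J. Probab. 21 (2016).

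\bibitem{Tz} N.~Tzvetkov, \emph{Quasi-invariant Gaussian measures for one dimensional Hamiltonian PDEs}, Forum Math. Sigma 3 (2015).

\end{thebibliography}
\end{document}
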